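\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\T}{{\mathsf T}}

\begin{document}

\title[Higher eigenvalues of the weighted Laplacian]{Sharp lower bounds for the higher eigenvalues of the weighted Laplacian in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35P15, 58J50, 53C21, 58J65}
\keywords{Eigenvalue estimates, Bakry-\'Emery manifolds, harmonic functions of polynomial growth, matrix-valued martingales.}

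\begin{abstract}
Let $(M^n,g,f)$ be complete with $\Ric+\nabla^2f\ge\kappa g$ and $\kappa>0$. We show that the weighted Laplacian has at most $C(d)\,n^{\lfloor d\rfloor}$ eigenvalues in $[0,d\kappa]$, where $C(d)$ depends on $d$ alone. For each integer $j$ it has at most $(1+o(1))\,n^j/j!$ eigenvalues in $[0,j\kappa]$ as $n\to\infty$, which is the count on Gaussian space. The same bounds hold for harmonic and ancient caloric functions of polynomial growth on manifolds with $\Ric\ge0$. Thus the spectral comparison proposed by E.~Milman and the dimension bound conjectured by Yau, both of which have counterexamples, are true asymptotically in the dimension at every fixed integer level.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

Throughout, $(M^n,g)$ is a complete connected Riemannian manifold without boundary, and $f\in C^\infty(M)$. We call $(M,g,f)$ a Bakry-\'Emery manifold with constant $\kappa$ if
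\[
\Ric_f:=\Ric+\nabla^2f\ge\kappa\,g .
\]
The weighted Laplacian $\Delta_f=\Delta-\langle\nabla f,\nabla\,\cdot\,\rangle$ is self-adjoint for the measure $e^{-f}d\mathrm{vol}$. The best lower bound for its first nonzero eigenvalue comes from an ordinary differential equation.

\begin{theorem}[Bakry and Qian \cite{BQ}]\label{thm:BQ}
Suppose $M$ is compact with diameter $D$ and $\Ric_f\ge\kappa g$. Then the first nonzero eigenvalue of $-\Delta_f$ is at least the first nonzero Neumann eigenvalue of
\begin{equation}\label{eq:model}
\vp''-\kappa\,t\,\vp'=-\mu\,\vp
\end{equation}
on $[-D/2,D/2]$.
\end{theorem}

Andrews and Ni \cite{AN} gave a proof by moduli of continuity, together with examples showing sharpness. Li and Wang \cite{LW1,LW2} extended the theorem to the weighted $p$-Laplacian. For $\kappa>0$ and $D=\infty$, it becomes the inequality $\lambda_1\ge\kappa$ of Bakry and \'Emery \cite{BE}. On the whole line, \eqref{eq:model} has eigenvalues $0,\kappa,2\kappa,\dots$, and Theorem \ref{thm:BQ} uses only the first nonzero one. This paper concerns what the others say about $M$.

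When $\kappa>0$, the spectrum of $-\Delta_f$ is discrete \cite{CZ}. We list it with multiplicity as $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ and put
\[
\cN(\lambda)=\#\{k\ge0:\lambda_k\le\lambda\}.
\]
The product of $n$ copies of the model is the Gaussian space $(\R^n,\kappa|x|^2/2)$. There $\cN(j\kappa)=\binom{n+j}{j}\sim n^j/j!$ for integers $j$. E.~Milman \cite{Mi} asked whether Gaussian space has the smallest eigenvalues among Bakry-\'Emery structures on $\R^n$, and whether the round metric does among metrics on $\mathbb S^n$ with $\Ric\ge(n-1)g$. The spherical statement holds for $n=2$ \cite{LWX,AHZ}, but both statements are false in general \cite{Ar,DM}. For unweighted manifolds, the classical substitute is a comparison of heat traces.

\begin{theorem}[B\'erard and Gallot, see \cite{Be}]\label{thm:BG}
If $f=0$ and $\Ric\ge(n-1)g$, then $\sum_ke^{-t\lambda_k(M)}\le\sum_ke^{-t\lambda_k(\mathbb S^n)}$ for all $t>0$.
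\end{theorem}

With $\kappa=n-1$, fixed $d>0$ and $n\to\infty$, this yields $\cN(d\kappa)\le(1+o(1))(en/d)^d$. If $d$ is not an integer, the power of $n$ here is larger than on the sphere. If $d$ is an integer, the constant is too large by a factor of about $\sqrt{2\pi d}$. Our first theorem removes both losses and allows an arbitrary weight. For $d\ge0$ set
\begin{equation}\label{eq:Cd}
C(d)=\exp\left(\frac{40(\lfloor d\rfloor+1)^3}{\lfloor d\rfloor+1-d}\right).
\end{equation}

\begin{theorem}\label{thm:main}
Let $(M^n,g,f)$ satisfy $\Ric_f\ge\kappa g$ with $\kappa>0$.
\begin{itemize}
\item[(i)] For every $d\ge0$ we have $\cN(d\kappa)\le C(d)\,n^{\lfloor d\rfloor}$. In terms of eigenvalues, for all integers $j\ge1$ and $k>n^{j-1}$,
\[
\lambda_k\ge\left(j-\frac{40j^3}{\log(k/n^{j-1})}\right)\kappa .
\]
\item[(ii)] Given an integer $j\ge1$ and $\eps>0$, there are $\delta>0$ and $n_0$, depending only on $j$ and $\eps$, such that for $n\ge n_0$,
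\[
\cN\big((j+\delta)\kappa\big)\le(1+\eps)\frac{n^j}{j!}.
\]
\end{itemize}
\end{theorem}

For instance, only $O(n)$ eigenvalues lie below $1.99\kappa$, although $n^2/2$ of them can equal $2\kappa$. The $j$-th distinct nonzero eigenvalue of the unit sphere is $j(j+n-1)=(j+o(1))(n-1)$, so (ii) has the following consequence.

\begin{corollary}\label{cor:sphere}
For each fixed integer $j\ge1$, as $n\to\infty$,
\[
\sup_{\Ric_{M^n}\ge(n-1)g}\ \frac{\cN_M\big(j(j+n-1)\big)}{\cN_{\mathbb S^n}\big(j(j+n-1)\big)}\longrightarrow1 .
\]
\end{corollary}

The counterpart of this problem for $\kappa=0$ is an older one. Suppose $\Ric\ge0$, and let $\mathcal H_d(M)$ be the space of harmonic functions with $|v(x)|\le C_v(1+\operatorname{dist}(x,x_0))^d$. Yau \cite{Ya} conjectured that $\mathcal H_d(M)$ is finite dimensional, and asked whether
\begin{equation}\label{eq:Yau}
\dim\mathcal H_d(M)\le\dim\mathcal H_d(\R^n).
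\end{equation}
Li and Tam \cite{LT} proved \eqref{eq:Yau} for $d=1$. Colding and Minicozzi \cite{CM1,CM2} proved finite dimensionality and the bound $C(n)d^{n-1}$ for $d\ge1$; see also Li \cite{Li}. That bound has the right order as $d\to\infty$, but for fixed $d$ it is at least exponential in $n$. Inequality \eqref{eq:Yau} holds for locally conformally flat manifolds \cite{CL}. In general it fails, for non-integer $d$ by Donnelly \cite{Do} and for integer $d$ by the recent preprints \cite{O1,O2}. Our second theorem shows that at a fixed integer degree the failure is of lower order in $n$.

We state it for the space $\mathcal P_d(M)\supset\mathcal H_d(M)$ of solutions of $v_t=\Delta v$ on $M\times(-\infty,0]$ with $|v(x,t)|\le C_v(1+\operatorname{dist}(x,x_0)+\sqrt{|t|})^d$; see \cite{CM3}.

\begin{theorem}\label{thm:harm}
Let $(M^n,g)$ satisfy $\Ric\ge0$.
\begin{itemize}
\item[(i)] For every $d\ge0$ we have $\dim\mathcal H_d(M)\le\dim\mathcal P_d(M)\le C(d)\,n^{\lfloor d\rfloor}$.
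\item[(ii)] With $j,\eps,\delta,n_0$ as in Theorem \ref{thm:main}, $\dim\mathcal P_{j+\delta}(M)\le(1+\eps)n^j/j!$ for $n\ge n_0$.
\end{itemize}
In particular, for each fixed integer $j\ge1$,
\[
\lim_{n\to\infty}\ \sup_{\Ric_{M^n}\ge0}\ \frac{\dim\mathcal H_j(M)}{\dim\mathcal H_j(\R^n)}=1 .
\]
\end{theorem}

No assumption is made on volume growth or on tangent cones at infinity. The exponent $\lfloor d\rfloor$ and the constant $1/j!$ are optimal in both theorems. In Theorem \ref{thm:main}, $C(d)$ must blow up as $d$ increases to an integer $\ge2$, and $\delta$ must tend to zero with $\eps$. We do not claim that the rate in \eqref{eq:Cd} is optimal, and we give no explicit values of $\delta$ and $n_0$. All results concern the linear case $p=2$.

We now describe the method. In the flat case one counts derivatives of order $j$, but a Ricci bound controls only two derivatives. We therefore evaluate $m$ independent functions along a diffusion and study their conditional covariance matrix. This matrix is a martingale. It starts at the identity and ends with most of its trace in eigenvalues comparable to $m$. The Ricci bound implies that trace moves between eigenvalues in steps whose ratio is at most about $n$, and that the average number of steps is at most the order of growth. This gives (i). When the count is tight, differentiation acts on the functions approximately as $n$ nilpotent matrices. Symmetry of the Hessian forces these to commute approximately, which produces the factor $1/j!$.

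The choice of a good scale by a determinant comes from \cite{CM1,Li}. Applying It\^o's formula to trace functionals of a covariance matrix is a device from Eldan's stochastic localization \cite{El}. An entropy method for counting harmonic functions appears in \cite{BDKY}.

Section 2 states a result containing both theorems and constructs the martingales. Section 3 contains the estimates for the covariance matrix. The two parts of the general result are proved in Sections 4 and 5, and the main theorems are deduced in Section 6. Section 7 gives the examples.

\section{Martingales Associated with the Weighted Laplacian}

Assume $\Ric_f\ge\kappa g$ with $\kappa\ge0$. Let $P_t=e^{t\Delta_f}$, and set
\[
c(s)=1+\kappa s,\qquad \tau(s)=\int_0^s\frac{dt}{2c(t)},\qquad P_{r,s}=P_{\tau(s)-\tau(r)} .
\]
Let $X_s$ be the diffusion with generator $\Delta_f/(2c(s))$ started at a point $x_0$. It does not explode. We construct it, with its stochastic parallel frame $U_s:\R^n\to T_{X_s}M$, from a standard Brownian motion $W$ in $\R^n$. Let $\F_s$ be the filtration of $W$, and write $\E_s=\E[\,\cdot\,|\F_s]$.

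We say that a smooth function $u$ on $M\times[0,\infty)$ has \emph{order at most $d$} if
\begin{equation}\label{eq:order}
u(\cdot,r)=P_{r,s}\,u(\cdot,s)\quad(r\le s),\qquad \E\,u(X_s,s)^4\le C_u(1+s)^{2d}.
\end{equation}

\begin{theorem}\label{thm:gen}
Let $u_1,\dots,u_m$ be linearly independent functions of orders at most $d_1,\dots,d_m$. Let $d=\frac1m\sum_a d_a$, and let $j\ge1$ be an integer.
\begin{itemize}
\item[(i)] If $d<j$, then $m\le\exp\big(40j^3/(j-d)\big)\,n^{j-1}$.
\item[(ii)] For each $\eps>0$ there are $\delta(j,\eps)>0$ and $n_0(j,\eps)$ such that $m\le(1+\eps)n^j/j!$ whenever $d\le j+\delta$ and $n\ge n_0$.
\end{itemize}
\end{theorem}

Curvature enters through two standard facts. The first is the gradient bound
\begin{equation}\label{eq:revP}
2t\,|\nabla P_tv|^2\le P_t(v^2),
\end{equation}
see \cite[Section 4.7]{BGL}. For the second, define $n\times n$ matrices $Q_{r,s}$, $r\le s$, by
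\[
\partial_sQ_{r,s}=-\frac1{2c(s)}\,Q_{r,s}\,U_s^{-1}(\Ric_f-\kappa)U_s,\qquad Q_{r,r}=I .
\]
They are invertible, and they satisfy $Q_{r,t}=Q_{r,s}Q_{s,t}$ and $\|Q_{r,s}\|\le1$. Write $D_sv=c(s)^{-1/2}U_s^{-1}\nabla v(X_s)$. Bismut's formula for $\nabla P_tv$ and It\^o's formula give the Clark--Ocone representation
\begin{equation}\label{eq:CO}
v(X_s)=\E\,v(X_s)+\int_0^s\big\langle\E_r[Q_{r,s}D_sv],\,dW_r\big\rangle
\end{equation}
for $v\in C_c^\infty(M)$; see \cite{CHL,Hs}. The usual damping matrix, built from $\Ric_f$ alone, equals $\sqrt{c(r)/c(s)}\,Q_{r,s}$, which accounts for the factors $c^{-1/2}$. Using cutoff functions, \eqref{eq:CO} extends to every smooth $v$ for which $v(X_s)$ and $|\nabla v|(X_s)$ are square integrable.

Let $u=(u_1,\dots,u_m)^\T$ and $Y_s=u(X_s,s)\in\R^m$. Let $N_s=(N_{s,1},\dots,N_{s,n})$ be the components of $D_su(\cdot,s)$, so each $N_{s,i}$ lies in $\R^m$. An $n\times n$ matrix $R$ acts on the index, by $(RN)_i=\sum_kR_{ik}N_k$. We write $|N|^2=\sum_i|N_i|^2$ and $NN^\T=\sum_iN_iN_i^\T$. Note that
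\begin{equation}\label{eq:contr}
(RN)(RN)^\T\le NN^\T\qquad\text{if }\|R\|\le1 .
\end{equation}

\begin{lemma}\label{lem:mart}
The fourth moments of $Y_s$ and $N_s$ are bounded by a polynomial in $s$, and the following hold.
\begin{itemize}
\item[(M1)] $dY_s=\sum_iN_{s,i}\,dW^i_s$.
\item[(M2)] $N_r=\E_r[Q_{r,s}N_s]$ for $r\le s$. The martingale $s\mapsto Q_{r,s}N_s$ has differential $Q_{r,s}\Theta_s\,dW_s$, where $\Theta_s$ is a symmetric $n\times n$ array of vectors in $\R^m$.
\item[(M3)] For $r<s$, the martingale $r\mapsto\E_r[Y_sY_s^\T]$ has differential
\[
\sum_i\E_r\big[(Q_{r,s}N_s)_iY_s^\T+Y_s(Q_{r,s}N_s)_i^\T\big]\,dW^i_r .
\]
\item[(M4)] For $r\le s_0$, the matrix $\E_r\int_{s_0}^\infty h(s)Y_sY_s^\T ds$ is almost surely positive definite whenever $h$ is a decaying exponential.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:order} and \eqref{eq:revP}, $|N_s|^2\le(1+\kappa)\E_s|Y_{s+1}|^2$. This gives the moment bounds. Property (M1) is It\^o's formula.

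Compare (M1) with \eqref{eq:CO} for $v=u(\cdot,s)$. This gives the first claim of (M2) for almost every $r$, and then for every $r$ by continuity in $L^2$. Hence $Q_{r,s}N_s$ is a martingale in $s$. It\^o's formula identifies its differential, with $\Theta_s$ the Hessian $c(s)^{-1}\nabla^2u(\cdot,s)$ read in the frame $U_s$. Property (M3) is \eqref{eq:CO} for the products $u_a(\cdot,s)u_b(\cdot,s)$.

For (M4), the heat kernel is positive. So a null vector would give a nontrivial linear combination of the $u_a$ that vanishes on $M\times(s_0,\infty)$. By \eqref{eq:order} it would vanish identically.
\end{proof}

By (M1), (M2) and \eqref{eq:contr}, the matrices $\E_r[Y_sY_s^\T]$ and $\E_r[N_sN_s^\T]$ are nondecreasing in $s\ge r$, and the second is the derivative of the first. We fix the probability density
\[
\omega(s)=e^{1-s}\,\mathbf 1_{\{s\ge1\}} .
\]

\begin{lemma}\label{lem:scale}
Let $d'>d$. After a rescaling of time and a linear change of coordinates in $\R^m$, both of which preserve the conclusions of Lemma \ref{lem:mart}, we have
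\begin{equation}\label{eq:norm}
\E\int\omega(s)Y_sY_s^\T ds=I,\qquad \nu:=\frac1m\,\E\int s\,\omega(s)|N_s|^2ds\le d' .
\end{equation}
\end{lemma}

\begin{proof}
Put $G(T)=\E\int\omega(s)Y_{Ts}Y_{Ts}^\T ds$. This matrix is positive definite. Hadamard's inequality and \eqref{eq:order} give $\log\det G(T)\le md\log T+C$ for $T\ge1$. So there is $T\ge1$ with
\[
md'\ge T\frac{d}{dT}\log\det G(T)=\E\int s\,\omega(s)\,\big|\sqrt T\,G(T)^{-1/2}N_{Ts}\big|^2ds .
\]
Replace $W_s$, $Y_s$, $N_s$, $Q_{r,s}$ by $W_{Ts}/\sqrt T$, $G(T)^{-1/2}Y_{Ts}$, $\sqrt T\,G(T)^{-1/2}N_{Ts}$, $Q_{Tr,Ts}$.
\end{proof}

In Sections 3--5 we use only Lemma \ref{lem:mart} and \eqref{eq:norm}. Let $y(s)=\E|Y_s|^2$. Then $y$ is nondecreasing and convex, and $y'(s)=\E|N_s|^2$. Integration by parts gives $\nu m=-y(1)+\int(s-1)\omega y$. Since $y(1)\le\int\omega y=m$, we obtain
\begin{equation}\label{eq:tail}
\int s\,\omega(s)\,y(s)\,ds\le(\nu+2)m .
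\end{equation}

\section{Estimates for the Covariance Matrix}

For $r\ge0$ define the $m\times m$ matrices
\begin{align*}
Z_r&=\E_r\int_0^\infty\omega\,Y_sY_s^\T ds,& Z_r^+&=\E_r\int_r^\infty\omega\,Y_sY_s^\T ds,\\
H_r&=\E_r\int_r^\infty\omega\,N_sN_s^\T ds,& B_{r,i}&=\E_r\int_r^\infty\omega\,(Q_{r,s}N_s)_iY_s^\T ds .
\end{align*}
Then $0<Z_r^+\le Z_r$, and $Z_r$ is an $L^2$-bounded martingale with $Z_0=I$. By (M3) and the stochastic Fubini theorem,
\begin{equation}\label{eq:dZ}
dZ_r=\sum_i\big(B_{r,i}+B_{r,i}^\T\big)\,dW^i_r .
\end{equation}
Put $C_i=B_{r,i}Z_r^{-1/2}$. Let $z_1,\dots,z_m$ be the eigenvalues of $Z_r$. In an orthonormal eigenbasis, set
\[
p_{ab}=p_{ab}(r)=\sum_{i=1}^n(C_i)_{ba}^2 .
\]
One may think of $p_{ab}$ as the rate at which trace is exchanged between $z_a$ and $z_b$. The dimension $n$ enters through the second inequality of the next lemma.

\begin{lemma}\label{lem:basic}
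We have $\sum_iC_iC_i^\T\le H_r\le Z_r$. Moreover,
\begin{equation}\label{eq:budget}
\E\int_0^\infty\sum_{a,b}p_{ab}\,dr\le\E\int_0^\infty\tr H_r\,dr=\nu m,
\end{equation}
\begin{equation}\label{eq:ratio}
\E\int_0^\infty\sum_{a,b}p_{ab}\,\frac{z_a}{z_b}\,dr\le n(\nu+2)m .
\end{equation}
\end{lemma}

\begin{proof}
Let $r'=\max\{r,1\}$. Since $\omega'=-\omega$ on $(1,\infty)$, integration by parts gives
\[
H_r=Z_r^+-\omega(r')\,\E_r[Y_{r'}Y_{r'}^\T]\le Z_r .
\]
The matrix Cauchy--Schwarz inequality and \eqref{eq:contr} give
\[
\sum_iC_iC_i^\T\le\sum_iB_{r,i}(Z_r^+)^{-1}B_{r,i}^\T\le\E_r\int_r^\infty\omega\,(Q_{r,s}N_s)(Q_{r,s}N_s)^\T ds\le H_r .
\]
Taking traces and using Fubini's theorem proves \eqref{eq:budget}. The same inequalities show that $\|Z_r^{-1/2}B_{r,i}(Z_r^+)^{-1/2}\|\le1$ for each $i$. Hence
\[
\sum_{a,b}p_{ab}\frac{z_a}{z_b}=\sum_{i=1}^n\|Z_r^{-1/2}B_{r,i}\|_{HS}^2\le n\tr Z_r^+ .
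\]
Finally, $\E\int_0^\infty\tr Z_r^+dr=\int s\,\omega y\le(\nu+2)m$ by \eqref{eq:tail}.
\end{proof}

\begin{lemma}\label{lem:ito}
Let $\ell>0$. Let $w$ be smooth, bounded and nondecreasing on $\R$, with $w=0$ on $(-\infty,1]$ and $zw'(z)\le2/\ell$. Let $\phi(z)=\int_0^zw$. Then for $0<t\le\infty$,
\[
\E\tr\phi(Z_t)\le\E\int_0^t\sum_{a,b}p_{ab}\Big(\big(w(z_a)-w(z_b)\big)_++\frac4\ell\Big)dr .
\]
\end{lemma}

\begin{proof}
Let $w_{ab}=(w(z_a)-w(z_b))/(z_a-z_b)\ge0$, interpreted as $w'(z_a)$ when $z_a=z_b$. The second derivative of $\tr\phi$ at $Z_r$ in a symmetric direction $V$ is $\sum_{a,b}w_{ab}V_{ab}^2$; see \cite[Chapter V]{Bh}. The coefficient of $dW^i$ in \eqref{eq:dZ} has entries $(C_i)_{ba}\sqrt{z_a}+(C_i)_{ab}\sqrt{z_b}$. So the drift of $\tr\phi(Z_r)$ equals
\[
\sum_{i,a,b}w_{ab}\Big((C_i)_{ba}^2z_a+(C_i)_{ba}(C_i)_{ab}\sqrt{z_az_b}\Big)\le\sum_{a,b}p_{ab}\,w_{ab}\big(z_a+\sqrt{z_az_b}\big).
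\]
If $z_a=z_b$, then $w_{ab}(z_a+\sqrt{z_az_b})\le4/\ell$. Otherwise let $x=\frac12|\log(z_a/z_b)|$ and $\Delta=w(z_a)-w(z_b)$. Then $|\Delta|\le4x/\ell$, and
\[
w_{ab}\big(z_a+\sqrt{z_az_b}\big)=\frac{\Delta}{1-\sqrt{z_b/z_a}}=\Delta_++\frac{|\Delta|}{e^x-1}\le\Delta_++\frac4\ell .
\]
Since $w$ is bounded, the stochastic integral in It\^o's formula is an $L^2$-bounded martingale. Also $\tr\phi(Z_0)=0$. The lemma follows.
\end{proof}

Next we check that at time $\infty$ most of the trace lies in large eigenvalues.

\begin{lemma}\label{lem:end}
For $\ell\ge1$ we have $\E\tr(Z_\infty-me^{-\ell})_+\ge m\big(1-(2\nu+4)/\ell\big)$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto the span of the vectors $Y_{1+k/\ell}$, for integers $0\le k\le\ell^2$, and let $\Pi^\perp=I-\Pi$. For $1\le s\le1+\ell$, compare $Y_s$ with its value at the preceding grid point. By convexity of $y$, this gives $\E|\Pi^\perp Y_s|^2\le y'(s)/\ell$. For $s>1+\ell$ use \eqref{eq:tail}. We get
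\[
\E\tr(\Pi^\perp Z_\infty)\le\frac{\nu m}\ell+\frac{(\nu+2)m}{\ell}.
\]
Now $\tr(Z_\infty-me^{-\ell})_+\ge\tr Z_\infty-\tr(\Pi^\perp Z_\infty)-me^{-\ell}\rank\Pi$. Since $\E\tr Z_\infty=m$ and $(\ell^2+1)e^{-\ell}\le2/\ell$, the claim follows.
\end{proof}

Fix a smooth nondecreasing function $\theta$ with $\theta=0$ on $(-\infty,0]$, $\theta=1$ on $[1,\infty)$ and $\theta'\le2$. For $\ell\ge1$, an \emph{$\ell$-staircase} is a function
\[
w(z)=\sum_{h=1}^j\theta\Big(\frac{\log z-\beta_h}{\ell}\Big)\quad(z>0),
\]
extended by zero, where
\[
\beta_1\ge0,\qquad\beta_{h+1}-\beta_h\ge\log n+2\ell,\qquad\beta_j\le\log m-2\ell .
\]
We call the intervals $[\beta_h,\beta_h+\ell]$ its \emph{steps}. An $\ell$-staircase exists exactly when
\begin{equation}\label{eq:room}
\log m\ge(j-1)\log n+2j\ell .
\end{equation}
Call a pair $(a,b)$ \emph{short} if $z_a\le ne^\ell z_b$. For a short pair, $w(z_a)-w(z_b)\le1$, because consecutive steps are at least $\log n+\ell$ apart.

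\begin{prop}\label{prop:count}
Assume $\nu\le j+1$. For every $\ell$-staircase $w$,
\[
\E\int_0^\infty\sum_{\substack{(a,b)\text{ short}\\ w(z_a)>w(z_b)}}p_{ab}\,dr\ \ge\ \Big(j-\frac{20j^2}{\ell}\Big)m .
\]
\end{prop}

\begin{proof}
Denote the left side by $J$. Since $w=j$ on $[me^{-\ell},\infty)$, its primitive satisfies $\phi(z)\ge j(z-me^{-\ell})_+$. By \eqref{eq:ratio}, the pairs that are not short contribute at most $e^{-\ell}(\nu+2)m$ to $\E\int\sum p_{ab}\,dr$. For those pairs we use $w(z_a)-w(z_b)\le j$. Lemmas \ref{lem:ito} and \ref{lem:end} and \eqref{eq:budget} then give
\[
jm-\frac{j(2\nu+4)m}{\ell}\le J+\frac{j(\nu+2)m}{\ell}+\frac{4\nu m}{\ell}.
\]
To finish, note that $j(3\nu+6)+4\nu\le3j^2+13j+4\le20j^2$.
\end{proof}

\section{The Case $d<j$}

\begin{proof}[Proof of Theorem \ref{thm:gen}(i)]
Take $d'\in(d,j)$ and apply Lemma \ref{lem:scale}. Let $\ell=\frac1{2j}\log(m/n^{j-1})$. If $\ell<1$, then $m\le e^{2j}n^{j-1}$, which is stronger than the claim. If $\ell\ge1$, then \eqref{eq:room} holds. Proposition \ref{prop:count} and \eqref{eq:budget} give
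\[
j-\frac{20j^2}{\ell}\le\nu\le d' .
\]
Thus $\log(m/n^{j-1})\le40j^3/(j-d')$. Let $d'$ decrease to $d$.
\end{proof}

\section{The Case $d$ Close to $j$}

This section proves Theorem \ref{thm:gen}(ii). Suppose it fails for some $j$ and some $\eps\in(0,1)$. Then there is a sequence of examples with $n\to\infty$, $d\le j+o(1)$ and $m>(1+\eps)n^j/j!$. Discarding the functions with the largest $d_a$ does not increase $d$. So, with Lemma \ref{lem:scale}, we may assume
\begin{equation}\label{eq:contra}
m=(1+\eps+o(1))\frac{n^j}{j!},\qquad\nu\le j+o(1).
\end{equation}
All limits below are taken along this sequence, and $n$ is assumed large. Constants $C$ do not depend on $n$. Choose integers $K=K_n\to\infty$ so slowly that
\[
4^K\le\sqrt{\log n},\qquad\nu\le j+4^{-K}.
\]

\subsection*{Location of the eigenvalues}

For $1\le\ell\le4^K$ and $0\le h\le j$, let
\[
I_h^\ell=\{z>0:|\log z-h\log n|\le c_0\ell\},
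\]
where $c_0=c_0(j)$ is fixed in the next proof. For each $\ell$ these intervals are disjoint. Call a pair $(a,b)$ \emph{$\ell$-regular} if $z_a\in I_h^\ell$ and $z_b\in I_{h-1}^\ell$ for some $1\le h\le j$. Define the nonnegative quantities
\[
\mathcal D(r)=\E\Big(\tr H_r-\sum_{a,b}p_{ab}\Big),\qquad \mathcal B_\ell(r)=\E\sum_{(a,b)\text{ not }\ell\text{-regular}}p_{ab}.
\]

\begin{lemma}\label{lem:tight}
For $1\le\ell\le4^K$ we have $\int_0^\infty(\mathcal D+\mathcal B_\ell)\,dr\le Cm/\ell$, with $C=C(j)$.
\end{lemma}

\begin{proof}
Condition \eqref{eq:room} holds. For $0\le k\le j$, let $w_k$ be the $\ell$-staircase with
\[
\beta_h=\begin{cases}(h-1)(\log n+2\ell),&h\le k,\\ \log m-2\ell-(j-h)(\log n+2\ell),&h>k.\end{cases}
\]
We have $\log m=j\log n+O(1)$. Hence there is $c_1=c_1(j)$ such that every step of $w_k$ lies within distance $c_1\ell$ of a point $h\log n$ with $h\in\{0,\dots,j\}\setminus\{k\}$. Set $c_0=c_1+1$.

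Suppose $(a,b)$ is short and $w_k(z_a)>w_k(z_b)$ for every $k$. The interval $[\log z_b,\log z_a]$ has length at most $\log n+\ell$ and meets a step of each $w_k$. It therefore comes within $c_1\ell$ of two different points $h\log n$ with $0\le h\le j$. As $\ell=o(\log n)$, these are consecutive, say $(h-1)\log n$ and $h\log n$. The bound on the length now gives $z_a\in I_h^\ell$ and $z_b\in I_{h-1}^\ell$. So the pair is $\ell$-regular.

Subtract Proposition \ref{prop:count} for $w_k$ from the equality in \eqref{eq:budget}. We find that
\[
\int_0^\infty\mathcal D\,dr+\E\int_0^\infty{\sum}'p_{ab}\,dr\le\Big(\nu-j+\frac{20j^2}\ell\Big)m\le\frac{(20j^2+1)m}{\ell},
\]
where $\sum'$ runs over the pairs that are not short or have $w_k(z_a)\le w_k(z_b)$. Summing over $k$ proves the lemma.
\end{proof}

Fix $\rho\in(0,1)$, to be chosen at the end. Constants may now depend on $\rho$. By Lemma \ref{lem:tight}, the function $2^K\mathcal D+\sum_{k=1}^K2^k\mathcal B_{4^k}$ has integral at most $Cm$. So there is a deterministic time $r=r_n\in(0,\rho)$ with
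\begin{equation}\label{eq:goodr}
\mathcal D(r)=o(m),\qquad\mathcal B_{4^k}(r)\le C2^{-k}m\quad(1\le k\le K).
\end{equation}
We keep this $r$ and write $Z=Z_r$. Since $r<1$, we have $Z=Z_r^+$. Define the $\F_r$-measurable matrices
\[
A_i=B_{r,i}Z^{-1}=C_iZ^{-1/2},\qquad1\le i\le n .
\]
Lemma \ref{lem:basic} gives
\begin{equation}\label{eq:row}
\sum_iA_iZA_i^\T\le Z .
\end{equation}

\subsection*{Negligible processes}

Consider a finite family $\xi=(\xi_\alpha(t))_{t\ge r}$ of progressively measurable $\R^m$-valued processes, one family for each $n$. The index set may depend on $n$. For $S\ge1$ put
\[
\Gamma_S(\xi)=\E_r\int_r^S\sum_\alpha\xi_\alpha\xi_\alpha^\T\,dt,\qquad\|\xi\|_S^2=\E\tr\Gamma_S(\xi).
\]
We call $\xi$ \emph{controlled} if for each $S$ there is $C_S$, independent of $n$, with $\Gamma_S(\xi)\le C_SZ$ almost surely. We call it \emph{negligible} if, in addition, $\|\xi\|_S^2=o(m)$ for each $S$. We write $\xi\approx\xi'$ when $\xi-\xi'$ is negligible. An $\F_r$-measurable family is regarded as constant in time.

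Both classes are closed under addition and under relabelling of indices. By \eqref{eq:contr}, they are also preserved when an adapted matrix of norm at most one acts on an index. If $\xi$ is a family of martingales with $d\xi_\alpha=\sum_k\zeta_{\alpha k}\,dW^k$, then the It\^o isometry gives
\begin{equation}\label{eq:iso}
\Gamma_S(\xi(r))+\Gamma_S(\zeta)\le S\,\Gamma_{S+1}(\xi),\qquad\Gamma_S(\xi)\le\Gamma_S(\xi(r))+S\,\Gamma_S(\zeta).
\end{equation}
In particular, the initial value and the integrand of a negligible martingale are negligible.

We will also use the following remark. If $F\ge0$ is nondecreasing, with scalar or symmetric matrix values, then
\begin{equation}\label{eq:mono}
F(t)\le e^S\int\omega F\qquad\text{for }t\le S .
\end{equation}
Applied to $\E_r[Y_tY_t^\T]$ and $\E_r[N_tN_t^\T]$, together with $H_r\le Z$, this shows that $Y$ and $N$ are controlled.

Write $A\xi$ for the family $(A_i\xi_\alpha)_{i,\alpha}$.

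\begin{lemma}\label{lem:A}
If $\xi$ is controlled, then $A\xi$ is controlled and $A^{j+1}\xi$ is negligible. If $\xi$ is negligible, so is $A\xi$.
\end{lemma}

\begin{proof}
That $A\xi$ is controlled follows from \eqref{eq:row}.

For $k\le K$ let $\ell=4^k$, and let $\Pi_h$ be the spectral projection of $Z$ for the interval $I_h^\ell$. Put
\[
A_i^{(k)}=\sum_{h=1}^j\Pi_{h-1}A_i\Pi_h .
\]
These matrices have four properties.

First, any product of $j+1$ of them, with the same $k$, is zero.

Second, they satisfy \eqref{eq:row}. Indeed, $\Pi_h$ commutes with $Z$, so
\[
\sum_iA_i^{(k)}Z(A_i^{(k)})^\T=\sum_{h}\Pi_{h-1}\Big(\sum_iA_i\Pi_hZA_i^\T\Big)\Pi_{h-1}\le\sum_h\Pi_{h-1}Z\Pi_{h-1}\le Z .
\]

Third, $A_i=Z^{1/2}(Z^{-1/2}C_i)Z^{-1/2}$, and $\|Z^{-1/2}C_i\|\le1$ by Lemma \ref{lem:basic}. Hence $\|\Pi_{h-1}A_i\Pi_h\|\le e^{c_0\ell}n^{-1/2}$, and
\[
\sum_{i=1}^n|A_i^{(k)}v|^2\le e^{2c_0\ell}|v|^2\qquad(v\in\R^m).
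\]

Fourth, $(A_i-A_i^{(k)})Z^{1/2}$ is obtained from $C_i$ by deleting the entries that correspond to $\ell$-regular pairs. So for controlled $\xi$, \eqref{eq:goodr} gives
\begin{equation}\label{eq:trunc}
\|(A-A^{(k)})\xi\|_S^2\le C_S\,\mathcal B_{4^k}(r)\le C\,C_S\,2^{-k}m .
\end{equation}

Let $\xi$ be negligible. For fixed $k$, the last two properties give
\[
\|A\xi\|_S\le e^{c_04^k}\|\xi\|_S+(C\,C_S\,2^{-k}m)^{1/2}.
\]
Divide by $\sqrt m$, let $n\to\infty$, and then let $k\to\infty$. This shows that $A\xi$ is negligible.

Finally, let $\xi$ be controlled and put $A'=A^{(K)}$. Then $A'\xi$ is controlled, and $A\xi\approx A'\xi$ by \eqref{eq:trunc}. Since $A$ preserves negligible families, induction gives $A^l\xi\approx(A')^l\xi$ for each fixed $l$. The right side is zero for $l=j+1$.
\end{proof}

\subsection*{Approximate commutation}

Let $\widetilde N_t=Q_{r,t}N_t$. Write the polar decomposition $Q_{r,t}=R_tO_t$, with $O_t$ orthogonal and $R_t$ symmetric, $0<R_t\le I$. Define
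\[
dW'_t=O_t\,dW_t,\qquad N'_t=O_tN_t,\qquad\Theta'_t=O_t\Theta_tO_t^\T .
\]
Then $W'$ is a Brownian motion, so \eqref{eq:iso} also holds for integrands with respect to $W'$. The array $\Theta'$ is symmetric, and
\begin{equation}\label{eq:prime}
dY=\sum_kN'_k\,dW'^k,\qquad\widetilde N=RN',\qquad d\widetilde N=R\,\Theta'\,dW' .
\end{equation}

\begin{lemma}\label{lem:deriv}
We have $N'\approx\widetilde N\approx AY$.
\end{lemma}

\begin{proof}
All three families are controlled. By the definitions of $A_i$ and $B_{r,i}$,
\[
\E_r\int\omega\,|\widetilde N-AY|^2=\E_r\int\omega\,|\widetilde N|^2-\sum_i\|C_i\|_{HS}^2 .
\]
Therefore
\[
\mathcal D(r)=\int\omega\,F_1+\int\omega\,F_2,\qquad F_1=\E|\widetilde N-AY|^2,\quad F_2=\E\big(|N|^2-|\widetilde N|^2\big).
\]
The function $F_1$ is nondecreasing because $\widetilde N-AY$ is a martingale. The function $F_2$ is nondecreasing too. To see this, let $r\le s\le t$. The quadratic form $v\mapsto|v|^2-|Q_{r,s}v|^2$ is nonnegative and $\F_s$-measurable, so (M2) and Jensen's inequality give
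\[
F_2(s)\le\E\big(|Q_{s,t}N_t|^2-|Q_{r,t}N_t|^2\big)\le F_2(t).
\]
By \eqref{eq:goodr} and \eqref{eq:mono}, both $F_1$ and $F_2$ are $o(m)$ uniformly on $[r,S]$. It remains to note that $(I-R)^2\le I-R^2$, and hence $|N'-\widetilde N|^2\le|N|^2-|\widetilde N|^2$.
\end{proof}

For a word $\mathbf i=(i_1,\dots,i_l)$ write $A_{\mathbf i}=A_{i_1}\cdots A_{i_l}$, so that $A^l\xi=(A_{\mathbf i}\xi)_{|\mathbf i|=l}$.

\begin{lemma}\label{lem:sym}
For each fixed $l$, the family $(A_{\mathbf i}Y_r)_{|\mathbf i|=l}$ differs by a negligible family from its symmetrization in $i_1,\dots,i_l$.
\end{lemma}

\begin{proof}
The martingale $\widetilde N-AY$ is negligible. By \eqref{eq:iso} and \eqref{eq:prime}, so is its integrand. Thus
\[
(R\Theta')_{ik}\approx A_iN'_k ,
\]
as families indexed by $(i,k)$. Apply $R$ to the index $k$, and use Lemmas \ref{lem:A} and \ref{lem:deriv}. We obtain
\[
(R\Theta'R)_{ik}\approx A_i\widetilde N_k\approx A_iA_kY .
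\]
The left side is symmetric in $i$ and $k$. Hence $[A_i,A_k]Y\approx0$.

Suppose $[A_i,A_k]A_{\mathbf i}Y\approx0$, where $\mathbf i$ ranges over the words of a given length. This family is a martingale. So its initial value $[A_i,A_k]A_{\mathbf i}Y_r$ and its integrand $[A_i,A_k]A_{\mathbf i}N'_q$ are negligible. By Lemmas \ref{lem:A} and \ref{lem:deriv}, we may replace $N'_q$ by $A_qY$, which lengthens the word by one. By induction, $[A_i,A_k]A_{\mathbf i}Y_r\approx0$ for words of every fixed length.

By Lemma \ref{lem:A}, we may also multiply on the left by words of a fixed length. So exchanging two adjacent letters changes $(A_{\mathbf i}Y_r)$ by a negligible family. Adjacent transpositions generate the symmetric group, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}(ii)]
Let $\Pi$ be the orthogonal projection onto the span of the symmetrizations of $A_{\mathbf i}Y_r$, over all words with $0\le|\mathbf i|\le j$. It is $\F_r$-measurable, and
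\[
\rank\Pi\le\sum_{l=0}^j\binom{n+l-1}{l}=\binom{n+j}{j}.
\]
We claim that $\|\Pi^\perp A^lY\|_S^2=o(m)$ for $0\le l\le j+1$ and every $S$. For $l=j+1$ this follows from Lemma \ref{lem:A}. Assume it for $l+1$. The martingale $\Pi^\perp A^lY$ has initial value $\Pi^\perp A^lY_r$, whose squared norm is $o(m)$ by Lemma \ref{lem:sym}. Its integrand is $\Pi^\perp A^lN'$. Since $A^lN'\approx A^{l+1}Y$, the integrand also has squared norm $o(m)$. The second inequality in \eqref{eq:iso} gives the claim for $l$.

Taking $l=0$ and using \eqref{eq:tail}, we get for every $S\ge1$
\begin{equation}\label{eq:perp}
\E\tr(\Pi^\perp Z)=\E\int\omega\,|\Pi^\perp Y_s|^2ds\le o(m)+\frac{(\nu+2)m}{S}.
\end{equation}

Since $r<\rho$, the matrix $Z$ has little trace in eigenvalues much larger than $1$. To make this precise, let $\eta>0$ and apply Lemma \ref{lem:ito} with $\ell=\eta$ and $w(z)=\theta(\eta^{-1}\log z)$. Then $\phi(z)\ge(z-e^\eta)_+$. For $t\le1$ we have $\E\sum p_{ab}(t)\le\E\tr H_t\le m$. Hence
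\[
\E\tr(Z-e^\eta)_+\le\Big(1+\frac4\eta\Big)\rho\,m .
\]
Now $\tr(\Pi Z)\le e^\eta\rank\Pi+\tr(Z-e^\eta)_+$, and $\E\tr Z=m$. Adding \eqref{eq:perp}, we obtain
\[
m\le e^\eta\binom{n+j}{j}+\Big(1+\frac4\eta\Big)\rho\,m+\frac{(\nu+2)m}{S}+o(m).
\]
Divide by $m$, use \eqref{eq:contra}, and let $n\to\infty$ and then $S\to\infty$. The result is
\[
1\le\frac{e^\eta}{1+\eps}+\Big(1+\frac4\eta\Big)\rho .
\]
This holds for all $\eta>0$ and $\rho\in(0,1)$. It is false when $e^\eta<1+\eps$ and $\rho$ is small. This contradiction completes the proof.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:harm}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\vp$ be an $L^2$ eigenfunction with eigenvalue $\lambda$, and put
\[
u(x,s)=e^{\lambda\tau(s)}\vp(x)=(1+\kappa s)^{\lambda/(2\kappa)}\vp(x).
\]
Then $u(\cdot,r)=P_{r,s}u(\cdot,s)$. The measure $e^{-f}d\mathrm{vol}$ is finite and $P_t$ is hypercontractive \cite{BE,BGL}, so $\vp\in L^8$. Let $p_t$ be the heat kernel. For $t\ge1$,
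\[
P_t(\vp^4)(x_0)\le\|p_1(x_0,\cdot)\|_{L^2}\,\|P_{t-1}(\vp^4)\|_{L^2}\le p_2(x_0,x_0)^{1/2}\,\|\vp\|_{L^8}^4 .
\]
Also, $\E\,u(X_s,s)^4$ is nondecreasing in $s$ by Jensen's inequality. Hence $u$ has order at most $\lambda/\kappa$.

Apply Theorem \ref{thm:gen} to the functions obtained in this way from the eigenvalues in $[0,d\kappa]$. Part (i), with $j=\lfloor d\rfloor+1$, gives $\cN(d\kappa)\le C(d)n^{\lfloor d\rfloor}$. Part (ii) gives statement (ii). For the bound on $\lambda_k$, we may assume $\lambda_k<j\kappa$. Part (i), applied to the first $k+1$ eigenfunctions, then gives $\log(k/n^{j-1})\le40j^3/(j-\lambda_k/\kappa)$, which is the claim.
\end{proof}

Corollary \ref{cor:sphere} follows, because $\cN_{\mathbb S^n}(j(j+n-1))\sim n^j/j!$.

\begin{proof}[Proof of Theorem \ref{thm:harm}]
Here $f=0$ and $\kappa=0$, so $X$ is Brownian motion on $M$. By Laplacian comparison, $\operatorname{dist}(X_s,x_0)$ is dominated by a Bessel process of dimension $n$ \cite{Hs}. So
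\[
\E\sup_{t\le s}\operatorname{dist}(X_t,x_0)^q\le C_{q,n}\,s^{q/2}\qquad(q>0),
\]
and the same holds from every starting point.

For $v\in\mathcal P_d(M)$, put $u(x,s)=v(x,-s/2)$. Then $u(X_s,s)$ is a local martingale, and by the moment bound it is a martingale. The same bound gives $\E\,u(X_s,s)^4\le C(1+s)^{2d}$. Thus $u$ has order at most $d$. Theorem \ref{thm:gen}, applied to any linearly independent set in $\mathcal P_d(M)$, gives (i) and (ii). The last assertion follows since
\[
\dim\mathcal H_j(\R^n)=\binom{n+j-1}{j}+\binom{n+j-2}{j-1}\sim\frac{n^j}{j!}.\qedhere
\]
\end{proof}

\section{Sharpness}

Gaussian space and $\R^n$ show that neither the exponent $\lfloor d\rfloor$ nor the constant $1/j!$ can be lowered. Two more examples show that, between the integers, Theorem \ref{thm:main} cannot hold with the Gaussian constant. Fix an integer $j\ge1$.

Let $M=(\mathbb S^k)^L$ with $k\ge j+2$, so that $n=kL$ and $\kappa=k-1$. Products of linear functions on $j$ distinct factors have eigenvalue $d\kappa$, where $d=j+j/(k-1)<j+1$. As $L\to\infty$,
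\[
\cN(d\kappa)\ge\binom Lj(k+1)^j\sim\Big(1+\frac1k\Big)^j\frac{n^j}{j!}.
\]
So $\delta$ in Theorem \ref{thm:main}(ii) must tend to zero with $\eps$.

Next, give $\mathbb{HP}^k$ the metric with sectional curvatures in $[1,4]$. It is Einstein with $\kappa=4(k+2)$, and its first nonzero eigenvalue $8(k+1)$ has multiplicity $k(2k+3)$. Let $M$ be the product of $(\mathbb{HP}^k)^L$ with the Gaussian space of dimension $4kL$ and constant $\kappa$, so that $n=8kL$. Multiply a first eigenfunction of one projective factor by a Hermite polynomial of degree $j-1$. The eigenvalue is $d\kappa$ with $d=j+1-2/(k+2)$, and as $L\to\infty$,
\[
\cN(d\kappa)\ge(1+o(1))\,\frac{2k+3}{2^{j+2}(j-1)!}\,n^j .
\]
Along these values of $d$, any admissible constant in Theorem \ref{thm:main}(i) is therefore at least $c_j/(j+1-d)$, for some $c_j>0$.

\begin{thebibliography}{99}

\bibitem{AN} B. Andrews and L. Ni, \emph{Eigenvalue comparison on Bakry-Emery manifolds}, Comm. Partial Differential Equations 37 (2012), 2081--2092.

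\bibitem{Ar} S. Aryan, \emph{Spectral obstructions to contracting transport maps on curved spaces}, arXiv:2605.24705.

\bibitem{AHZ} S. Aryan, B.-X. Han and Z.-N. Zhu, \emph{Contracting transport maps on Riemannian manifolds}, arXiv:2607.27711.

\bibitem{BE} D. Bakry and M. \'Emery, \emph{Diffusions hypercontractives}, S\'eminaire de Probabilit\'es XIX, Lecture Notes in Math. 1123, Springer, 1985, 177--206.

\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.

\bibitem{BQ} D. Bakry and Z. Qian, \emph{Some new results on eigenvectors via dimension, diameter, and Ricci curvature}, Adv. Math. 155 (2000), 98--153.

\bibitem{BDKY} I. Benjamini, H. Duminil-Copin, G. Kozma and A. Yadin, \emph{Disorder, entropy and harmonic functions}, Ann. Probab. 43 (2015), 2332--2373.

\bibitem{Be} P. B\'erard, \emph{Spectral Geometry: Direct and Inverse Problems}, Lecture Notes in Math. 1207, Springer, 1986.

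\bibitem{Bh} R. Bhatia, \emph{Matrix Analysis}, Springer, 1997.

\bibitem{CL} X. Cai and M. Lai, \emph{Dimension of polynomial growth harmonic functions on locally conformally flat manifolds with nonnegative Ricci curvature}, arXiv:2608.04553.

\bibitem{CHL} M. Capitaine, E. P. Hsu and M. Ledoux, \emph{Martingale representation and a simple proof of logarithmic Sobolev inequalities on path spaces}, Electron. Comm. Probab. 2 (1997), 71--81.

\bibitem{CZ} X. Cheng and D. Zhou, \emph{Eigenvalues of the drifted Laplacian on complete metric measure spaces}, Commun. Contemp. Math. 19 (2017), 1650001.

\bibitem{CM1} T. H. Colding and W. P. Minicozzi II, \emph{Harmonic functions on manifolds}, Ann. of Math. 146 (1997), 725--747.

\bibitem{CM2} T. H. Colding and W. P. Minicozzi II, \emph{Weyl type bounds for harmonic functions}, Invent. Math. 131 (1998), 257--298.

\bibitem{CM3} T. H. Colding and W. P. Minicozzi II, \emph{Optimal bounds for ancient caloric functions}, Duke Math. J. 170 (2021), 4171--4182.

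\bibitem{Do} H. Donnelly, \emph{Harmonic functions on manifolds of nonnegative Ricci curvature}, Internat. Math. Res. Notices (2001), 429--434.

\bibitem{DM} W. Dudarov and D. Mikulincer, \emph{Geometric obstructions to Lipschitz transport between weighted Hessian $\mathrm{CD}(\kappa,\infty)$ manifolds}, arXiv:2606.11085.

\bibitem{El} R. Eldan, \emph{Thin shell implies spectral gap up to polylog via a stochastic localization scheme}, Geom. Funct. Anal. 23 (2013), 532--569.

\bibitem{Hs} E. P. Hsu, \emph{Stochastic Analysis on Manifolds}, Amer. Math. Soc., 2002.

\bibitem{Li} P. Li, \emph{Harmonic sections of polynomial growth}, Math. Res. Lett. 4 (1997), 35--44.

\bibitem{LT} P. Li and L.-F. Tam, \emph{Linear growth harmonic functions on a complete manifold}, J. Differential Geom. 29 (1989), 421--425.

\bibitem{LW1} X. Li and K. Wang, \emph{Sharp lower bound for the first eigenvalue of the weighted $p$-Laplacian I}, J. Geom. Anal. 31 (2021), 8686--8708.

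\bibitem{LW2} X. Li and K. Wang, \emph{Sharp lower bound for the first eigenvalue of the weighted $p$-Laplacian II}, Math. Res. Lett. 28 (2021), 1459--1479.

\bibitem{LWX} S. Lin, H. Wang and G. Xu, \emph{Eigenvalues on spheres}, arXiv:2607.11544.

\bibitem{Mi} E. Milman, \emph{Spectral estimates, contractions and hypercontractivity}, J. Spectr. Theory 8 (2018), 669--714.

\bibitem{O1} OpenAI, \emph{A counterexample to integer-degree harmonic dimension comparison}, preprint, September 2026, github.com/openai/math.

\bibitem{O2} OpenAI, \emph{A three-dimensional counterexample to integer-degree harmonic dimension comparison}, preprint, September 2026, github.com/openai/math.

\bibitem{Ya} S.-T. Yau, \emph{Nonlinear analysis in geometry}, Enseign. Math. 33 (1987), 109--158.

\end{thebibliography}

\end{document}
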